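\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\def\phi{\varphi}
\def\L{\Lambda}

\title{Infinite Approximate Subgroups of Chevalley Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the approximate subgroups that generate a Chevalley group $\G(k)$ of rank at least two, where $k$ is any infinite field of characteristic zero or of very good characteristic. Each of them, say $\L$, is contained in a cut-and-project set which is itself contained in $\L^{17}$, and which comes from a locally compact completion of $k$. This is a counterpart over infinite fields of the product theorem for finite simple groups of Lie type, and a Meyer-type theorem with no assumption of discreteness, co-volume or amenability. Along the way we determine all homomorphisms with dense image from $\G(k)$ to compactly generated locally compact groups.
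\end{abstract}

\maketitle

\section{Introduction}

Approximate subgroups, introduced by Tao \cite{Tao}, are subsets of groups that are closed under multiplication up to a finite error. The theory of finite approximate subgroups of linear groups rests on the product theorem of Helfgott \cite{Helfgott}, Breuillard, Green and Tao \cite{BGTlinear} and Pyber and Szab\'o \cite{PyberSzabo}. It says that a $K$-approximate subgroup generating a Chevalley group over a finite field either has at most $K^C$ elements, or covers the group with $K^C$ translates, where $C$ depends only on the rank.

For infinite approximate subgroups, explicit structure theorems have required other hypotheses. One is solubility, as in the work of Machado \cite{MachadoSoluble}, or more generally amenability \cite{MachadoClosed}. Another is to be an approximate lattice in the sense of Bj\"orklund and Hartnick \cite{BH}, as in Meyer's theorem on quasi-crystals \cite{Meyer} and its extensions by Hrushovski \cite{Hrushovski} and Machado \cite{MachadoLinear}. Hrushovski also proved that every approximate subgroup comes from a quasi-homomorphism to a locally compact group, but his theorem does not say which quasi-homomorphisms a given group has. Here we keep only the hypothesis of the product theorem, that the approximate subgroup generates, and we obtain a complete list over infinite fields.

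\medbreak

We call a subset $\L$ of a group a \emph{$K$-approximate subgroup} when $e\in\L=\L^{-1}$ and $K$ left translates of $\L$ cover $\L^2$, and an \emph{approximate subgroup} when this holds for some finite $K$. Here $\L^n$ is the set of products of $n$ elements of $\L$. Two subsets are \emph{commensurable} when each is covered by finitely many left translates of the other. The basic examples are the cut-and-project sets $f^{-1}(\Omega)$, where $f$ is a homomorphism to a locally compact group and $\Omega$ is a symmetric relatively compact neighbourhood of the identity. The map $f$ is then called a \emph{good model}.

Throughout, $k$ is an infinite field and $\G$ is a simply connected Chevalley group whose root system $\Phi$ is irreducible of rank $r\geq 2$. We assume that the characteristic $p$ of $k$ is zero or \emph{very good}. This means $p\nmid r+1$ in type $A_r$, $p\neq 2$ in all other types, $p\neq 3$ in the exceptional types, and $p\neq 5$ in type $E_8$. The reader may think of $\SL_n$ with $n\geq 3$ invertible in $k$.

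By a \emph{completion} of $k$ we mean a pair $(A,\sigma)$, where $A$ is a finite product of finite-dimensional commutative algebras over local fields and $\sigma:k\to A$ is a ring homomorphism with dense image. Local fields may be archimedean, and we allow the zero ring $A=0$. We also write $\sigma$ for the induced homomorphism from $\G(k)$ to the locally compact group $\G(A)$.

\begin{theorem}\label{main}
Let $\L$ be an approximate subgroup that generates $\G(k)$. Then there are a completion $(A,\sigma)$ of $k$ and a symmetric relatively compact neighbourhood $\Omega$ of the identity in $\G(A)$ such that
$$\L\subset\sigma^{-1}(\Omega)\subset\L^{17}.$$
The map $\L\mapsto(A,\sigma)$ induces a bijection between commensurability classes of approximate subgroups generating $\G(k)$ and isomorphism classes of completions of $k$.
\end{theorem}

The exponent depends on none of $\G$, $k$ and $K$. In particular, if $\L$ is a $K$-approximate subgroup then $K^{16}$ translates of $\L$ cover $\sigma^{-1}(\Omega)$. The case $A=0$ is the second alternative of the product theorem, and the other cases have no counterpart over finite fields. The algebra $A$ may have nilpotent elements. For instance, let $k=\Q(x)$ and let $\tau\in\R$ be transcendental. The completion $f\mapsto f(\tau)+f'(\tau)\varepsilon\in\R[\varepsilon]/(\varepsilon^2)$ corresponds to the set of matrices whose entries and their first derivatives are bounded at $\tau$ by a given constant.

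When $k$ is a global field, Theorem \ref{main} is an arithmeticity statement. The commensurability classes correspond to the finite sets of places of $k$, each class consists of approximate lattices in an adelic group, and only finitely many classes occur for a given $K$ (Corollary \ref{global}). At the other extreme, if $k$ embeds in no local field then $\L^{16}=\G(k)$ (Corollary \ref{nolocal}).

The main step is a superrigidity theorem in which nothing is assumed about the linearity of the target.

\begin{theorem}\label{rigidity}
Let $L$ be a compactly generated locally compact group and let $\rho:\G(k)\to L$ be a homomorphism with dense image. Then there are a completion $(A,\sigma)$ of $k$ and a continuous, proper and surjective homomorphism $\phi:\G(A)\to L$, with finite central kernel, such that $\rho=\phi\circ\sigma$.
\end{theorem}

For linear targets, descriptions of this kind go back to Borel and Tits \cite{BorelTits}. Rapinchuk \cite{Rapinchuk} obtained them for linear representations of Chevalley groups with non-reductive image. For totally disconnected targets and number fields, the closest result is the adelic rigidity theorem of Shalom and Willis \cite{SW}, whose proof uses bounded generation of arithmetic groups and the congruence subgroup property. Neither is used here. Compact generation cannot be dropped, as the identity map of the discrete group $\G(k)$ shows. For approximate subrings, related structure theorems are due to Krupi\'nski and Machado \cite{KM}.

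Our results stop short of a classification of all approximate subgroups of $\G(k)$. They do not treat rank one, nor approximate subgroups that generate a proper subgroup. A description of the latter would have to deal with the Greenberg--Shalom question on commensurators of thin groups \cite{BFMvL}, on which we make no progress.

\medbreak

We now outline the proofs. Following Kassabov and Sapir \cite{KS} and Rapinchuk \cite{Rapinchuk}, we turn the closure in $L$ of a root subgroup into a locally compact ring $A$. When $L$ is totally disconnected, two things could go wrong: $A$ could be discrete, or it could have infinitely many local factors like a ring of adeles. We exclude the first by finding root elements in commensurated subgroups of $\G(k)$, and the second by using compact generation. The general case of Theorem \ref{rigidity} is assembled from the totally disconnected and the real linear cases.

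Hrushovski's theorem then gives Theorem \ref{main}, up to a possible twist by a central extension. We remove the twist and obtain the exponent $17$ with the same tool: every element close to the identity is a product of four conjugates of a fixed regular element and its inverse, by conjugators that are also close to the identity. This is a form of van der Waerden's argument for the continuity of representations of compact simple Lie groups \cite{vdW}.

\section{Technical results about small elements}

Set $\Gamma:=\G(k)$. We use the standard facts on Chevalley groups from \cite{Steinberg}. We write $T$ for the split maximal torus, $U$ and $U^-$ for the opposite maximal unipotent subgroups, $x_\alpha$ and $h_\alpha$ for the root and coroot homomorphisms, $\alpha_1,\ldots,\alpha_r$ for the simple roots and $\theta$ for the highest root. An element $t\in T(k)$ is \emph{regular} if $\alpha(t)\neq1$ for all $\alpha\in\Phi$. Our commutators are $[x,y]=xyx^{-1}y^{-1}$.

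Every proper normal subgroup of $\Gamma$ is finite and central, so $\Gamma$ has no proper subgroup of finite index. It is not finitely generated, because an infinite field is not a finitely generated ring. The assumption on the characteristic ensures that the centre of $\G$ is \'etale, that the Lie algebra $\g$ is absolutely simple, and that the structure constants $N_{\alpha\beta}$ are invertible in $k$ whenever $\alpha+\beta\in\Phi$.

Let $(A,\sigma)$ be a completion of $k$. Then $A$ is a finite product of local rings, its group of units is open, and inversion is continuous. The group $\G(A)$ is generated by root elements, so $\sigma(\Gamma)$ is dense in it. Hence, for every neighbourhood $N$ of $e$ in $\G(A)$, a subset of $\Gamma$ with relatively compact image is covered by finitely many left translates of $\sigma^{-1}(N)$. Every neighbourhood of a point of $A$ has infinite preimage in $k$, so $\sigma^{-1}(N)\cap T(k)$ is Zariski-dense in $T$.

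\begin{lemma}\label{unipotents}
For every neighbourhood $N$ of $e$ in $\G(A)$ there is a neighbourhood $W$ of $e$ such that every $g\in\sigma^{-1}(W)$ can be written $g=u_1v_1u_2v_2$ with $u_1,u_2\in U(k)\cap\sigma^{-1}(N)$ and $v_1,v_2\in U^-(k)\cap\sigma^{-1}(N)$.
\end{lemma}

\begin{proof}
For $A=0$ this is the factorisation $\Gamma=U(k)U^-(k)U(k)U^-(k)$, proved in \cite{VSS}. Suppose $A\neq0$. Choose $b\in k^\times$ with $\sigma(b)$ so small that $v_0:=\prod_i x_{-\alpha_i}(b)$ and its inverse are mapped to the interior of $N$.

Consider an element $y=vtu$ of the big cell $U^-TU$, with $t=\prod_i h_{\alpha_i}(t_i)$. Write $v=v'x_{-\alpha_i}(b_i)$, where $v'$ lies in the subgroup generated by the negative root subgroups other than that of $-\alpha_i$. This subgroup is normalised by $x_{\alpha_i}$. For $d:=1+ab_i\neq0$ we have
$$x_{\alpha_i}(a)\,x_{-\alpha_i}(b_i)=x_{-\alpha_i}(b_i/d)\,h_{\alpha_i}(d)\,x_{\alpha_i}(a/d).$$
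So $x_{\alpha_i}(a)y$ lies in the big cell and its $T$-component is $h_{\alpha_i}(d)t$. If $b_i\neq0$, the choice $a=(t_i^{-1}-1)/b_i$ replaces $t_i$ by $1$ and leaves the other $t_j$ unchanged.

Apply this to $y=gv_0$ for $i=1,\ldots,r$ in turn. We obtain $u_0gv_0=vu$ with $u_0,u\in U$ and $v\in U^-$, that is, $g=u_0^{-1}vuv_0^{-1}$. The map $g\mapsto(u_0,v,u)$ is a rational map over $k$. It is regular at $g=e$, where all the $b_i$ equal $b$, and its value there is $(e,v_0,e)$. It is therefore defined and continuous on a neighbourhood of $e$ in $\G(A)$, and it is defined at every $g\in\Gamma$ whose image lies in that neighbourhood.
\end{proof}

\begin{lemma}\label{conjugates}
Let $t\in T(k)$ be regular and let $N$ be a neighbourhood of $e$ in $\G(A)$. There is a neighbourhood $W$ of $e$ such that every element of $\sigma^{-1}(W)$ is a product of four elements of the form $xt^{\pm1}x^{-1}$ with $x\in\sigma^{-1}(N)$.
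\end{lemma}

\begin{proof}
Since $t$ is regular, $x\mapsto[x,t]$ is an automorphism of the $k$-variety $U$ that fixes $e$. So if $u\in U(k)$ and $\sigma(u)$ is close enough to $e$, then $ut=xtx^{-1}$ for some $x\in\sigma^{-1}(N)$. In the same way, if $v\in U^-(k)$ and $\sigma(v)$ is close enough to $e$, then $t^{-1}v=yt^{-1}y^{-1}$ for some $y\in\sigma^{-1}(N)$. Now write $u_iv_i=(u_it)(t^{-1}v_i)$ in Lemma \ref{unipotents}.
\end{proof}

The next lemma is the source of the absolute exponent in Theorem \ref{main}.

\begin{lemma}\label{sixteen}
Let $\Xi\subset\Gamma$ be symmetric. Suppose that finitely many left translates of $\Xi$ cover $\sigma^{-1}(N)$ for some neighbourhood $N$ of $e$ in $\G(A)$. Then $\sigma^{-1}(W)\subset\Xi^{16}$ for some neighbourhood $W$ of $e$.
\end{lemma}

\begin{proof}
We may take $N$ symmetric and relatively compact. Set $X:=\sigma^{-1}(N)$. Taking inverses, we find a finite set $F$ with $X\subset\Xi F$. For $f\in F$, the set $fXf^{-1}$ has relatively compact image, so finitely many left translates of $\Xi$ cover it. Equivalently, finitely many left translates of $f^{-1}\Xi f$ cover $X$.

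Partition $X\cap T(k)$ into finitely many pieces such that, for each $f\in F$, each piece lies in a single left translate of $f^{-1}\Xi f$. One of the pieces is Zariski-dense in $T$, so it contains $t_1,t_2$ with $t:=t_1^{-1}t_2$ regular. By construction $ftf^{-1}\in\Xi^2$ for all $f\in F$. If $x=\xi f\in X$ with $\xi\in\Xi$ and $f\in F$, then
$$xt^{\pm1}x^{-1}=\xi\,(ft^{\pm1}f^{-1})\,\xi^{-1}\in\Xi^4.$$
We conclude by Lemma \ref{conjugates}.
\end{proof}

\section{Commensurated subgroups}

A subgroup $\Delta\subset\Gamma$ is \emph{commensurated} if it is commensurable to all of its conjugates. In this section we show that an infinite commensurated subgroup contains infinitely many root elements. Extracting root elements by commutators is the classical method for normal subgroups, and Venkataramana \cite{Venkataramana} applied such computations to commensurated subgroups of arithmetic groups. The constraint is that we may take a commutator with a given $x\in\Gamma$ only after passing to a finite index subgroup of $\Delta$ that depends on $x$.

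\begin{proposition}\label{roots}
Suppose that $k$ is not algebraic over a finite field, and let $\Delta\subset\Gamma$ be an infinite commensurated subgroup. Then $\Delta\cap x_\theta(k)$ is infinite.
\end{proposition}

\begin{proof}
The identity component of the Zariski-closure of $\Delta$ is non-trivial and normalised by $\Gamma$. So $\Delta$ and its subgroups of finite index are Zariski-dense in $\G$.

\begin{claim}\label{dense}
The group $\Delta$ has a finitely generated Zariski-dense subgroup.
\end{claim}

We first show that $\Delta$ is not a torsion group. In characteristic zero a linear torsion group is virtually abelian by the Jordan--Schur theorem, so it is not Zariski-dense. Suppose that $p>0$ and that $\Delta$ is torsion, and let $\Delta'\subset\Delta$ have finite index. By Burnside's theorem $\Ad(\Delta')$ contains a basis of $\End(\g\otimes\bar k)$. All elements of $\Ad(\Delta)$ have trace in $\bar\F_p$ and the trace form is non-degenerate, so all elements of $\Ad(\Delta)$ have coordinates in $\bar\F_p$ in this basis. Thus the $\bar\F_p$-span of $\Ad(\Delta')$ is an $\bar\F_p$-form of $\End(\g\otimes\bar k)$ that does not depend on $\Delta'$. It is therefore preserved under conjugation by $\Ad(g)$ for every $g\in\Gamma$, and this conjugation has all its eigenvalues in $\bar\F_p$. For $g=h_\theta(t)$ one of the eigenvalues is $t^2$. So $k$ is algebraic over $\F_p$, a contradiction.

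Now choose a finitely generated subgroup of $\Delta$ whose Zariski-closure has maximal dimension. This dimension is positive. Adding one more generator does not change the identity component of the closure, so that component is normalised by $\Delta$ and equals $\G$. This proves Claim \ref{dense}.

\begin{claim}\label{sltwo}
Some conjugate of $\Delta$ contains the image of a matrix $c\in\SL_2(k)$, whose eigenvalues are not roots of unity, under the homomorphism $\SL_2\to\G$ attached to a long simple root $\alpha$.
\end{claim}

Let $\Delta_0$ be given by Claim \ref{dense}. It lies in $\G(k_0)$ for a finitely generated subfield $k_0$. Set $u:=x_\theta(1)$, which is centralised by $U$. There is a subgroup $\Delta_1\subset\Delta_0$ of finite index such that $[\delta,u]\in\Delta$ for all $\delta\in\Delta_1$. Let $w\in\G(k_0)$ be the standard representative of the longest element of the Weyl group. If $\delta\in\Delta_1$ lies in the open Bruhat cell, write $\delta=u_1wtu_2$ with $u_1,u_2\in U(k_0)$ and $t\in T(k_0)$. Then
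$$[\delta,u]=u_1\,x_{-\theta}(s)\,x_\theta(-1)\,u_1^{-1},\qquad s=\pm\theta(t)\in k_0.$$
The element $x_{-\theta}(s)x_\theta(-1)$ is the image of a matrix of trace $2-s$ in the copy of $\SL_2$ attached to $\theta$. Since $s$ is a non-constant regular function on the open cell and $\Delta_1$ is Zariski-dense, $s$ takes infinitely many values on $\Delta_1$. But the finitely generated field $k_0$ contains only finitely many numbers $\zeta+\zeta^{-1}$ with $\zeta$ a root of unity. So for some $\delta$ the eigenvalues are not roots of unity. As $\theta$ is conjugate to a long simple root, Claim \ref{sltwo} follows.

\medbreak

Conjugates of $\Delta$ are commensurable to $\Delta$, so we may assume that $\Delta$ contains the image of $c$, which we still call $c$. Let $\beta$ be a simple root adjacent to $\alpha$. For $j=1,2$ let $N_j\subset U(k)$ be generated by the root subgroups whose roots have $\beta$-coefficient at least $j$. The copy of $\SL_2(k)$ attached to $\alpha$ normalises $N_1$ and $N_2$. Since $\alpha$ is long, it acts on the image of $x_\beta(k)x_{\alpha+\beta}(k)$ in $N_1/N_2$ by its standard representation. Hence the commutators $[c^m,x_\beta(1)]\in N_1$, for $m\in\Z$, are pairwise distinct. They lie in $\Delta$ for all $m$ in a subgroup of $\Z$ of finite index. So $\Delta\cap U(k)$ is infinite.

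For $h\geq1$ let $U_h\subset U(k)$ be generated by the root subgroups of height at least $h$. We identify $U_h/U_{h+1}$ with the sum $\g_h$ of the root spaces of height $h$. Take $h$ maximal such that $\Delta\cap U_h$ is infinite, and suppose that $h$ is less than the height of $\theta$. There is a subgroup $I\subset\Delta\cap U_h$ of finite index such that $[x_{\alpha_i}(1),y]$ lies in the finite group $\Delta\cap U_{h+1}$ for all $y\in I$ and all $i$. The image of $I$ in $\g_h$ is an infinite subgroup, and the commutator with $x_{\alpha_i}(1)$ induces the map $\ad(e_{\alpha_i}):\g_h\to\g_{h+1}$, where $e_{\alpha_i}$ is the corresponding root vector. So some non-zero $Y\in\g_h$ is killed by all the $\ad(e_{\alpha_i})$. These root vectors generate the Lie algebra of $U$. By the Poincar\'e--Birkhoff--Witt theorem, the ideal of $\g$ generated by $Y$ then has no component of height greater than $h$. This contradicts the simplicity of $\g$. Thus $U_h=x_\theta(k)$.
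\end{proof}

\section{Homomorphisms to locally compact groups}

This section contains the proof of Theorem \ref{rigidity}. The first lemma is the locally compact version of a construction from \cite{KS,Rapinchuk}.

\begin{lemma}\label{ring}
Let $\rho:\Gamma\to L$ be a homomorphism to a locally compact group. There are a locally compact commutative unital ring $A$, a ring homomorphism $\sigma:k\to A$ with dense image, and closed embeddings $X_\alpha:(A,+)\to L$ such that $X_\alpha\circ\sigma=\rho\circ x_\alpha$ for all $\alpha\in\Phi$.
\end{lemma}

\begin{proof}
Call a map a \emph{word} if it is given by a group word with constants in $\Gamma$. We claim that the following maps are words:
\begin{enumerate}
\item $x_\alpha(a)\mapsto x_\beta(a)$, for all $\alpha,\beta\in\Phi$;
\item $(x_\theta(a),x_\theta(b))\mapsto x_\theta(ab)$.
\end{enumerate}
For roots of equal length, (1) is obtained by conjugating and possibly inverting. If $\Phi$ has long roots $\alpha,\beta$ spanning a subsystem of type $A_2$ with $\alpha+\beta\in\Phi$, then (2) follows from $[x_\alpha(a),x_\beta(b)]=x_{\alpha+\beta}(\pm ab)$. This settles the simply laced types, and it gives (2) in type $G_2$.

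If there are two root lengths, let $\alpha$ and $\beta$ be adjacent simple roots with $\alpha$ long and $\beta$ short. Then
$$[x_\alpha(a),x_\beta(b)]=x_{\alpha+\beta}(\pm ab)\,x_{\alpha+2\beta}(\pm ab^2)\,z,$$
where $z=e$ except in type $G_2$. In that type, and for fixed $b$, the element $z$ is a product of long root elements whose parameters are constant multiples of $a$ and $a^2$, so it is a word in $x_\alpha(a)$ by (2). In all cases $q_b:=x_{\alpha+\beta}(\pm ab)x_{\alpha+2\beta}(\pm ab^2)$ is a word in $x_\alpha(a)$ for fixed $b$, and so is $q_bq_{-b}^{-1}=x_{\alpha+\beta}(\pm2ab)$. Thus $x_\alpha(a)\mapsto x_{\alpha+\beta}(ca)$ is a word for every $c\in k$. In the other direction, there are short roots $\gamma,\gamma'$ with $\gamma+\gamma'$ long and $[x_\gamma(a),x_{\gamma'}(b)]=x_{\gamma+\gamma'}(Nab)$, where $N$ is $\pm2$, or $\pm3$ in type $G_2$. As $N$ is invertible, (1) and (2) follow.

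Let $A$ be the closure of $\rho(x_\theta(k))$ in $L$, and set $\sigma:=\rho\circ x_\theta$. Words define continuous maps on powers of $L$. The word (2) therefore defines a continuous product on $A$, and the ring axioms hold by density. The words (1) define mutually inverse continuous homomorphisms between $A$ and the closure of $\rho(x_\alpha(k))$.
\end{proof}

By density, the maps $X_\alpha$ satisfy the Chevalley commutator formula over $A$. The next lemma reduces our problem to the structure of $A$. Its proof uses the failure of equicontinuity of conjugation, as do the closed image theorems for semisimple groups (see \cite{BG}).

\begin{lemma}\label{extension}
In Lemma \ref{ring}, suppose that $\rho$ has dense image and that $(A,\sigma)$ is a completion of $k$. Then $\rho=\phi\circ\sigma$ for a continuous, proper and surjective homomorphism $\phi:\G(A)\to L$ with finite central kernel.
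\end{lemma}

\begin{proof}
If $A=0$ then $\rho$ is trivial, so assume $A\neq0$. By Lemma \ref{unipotents}, an element $g\in\Gamma$ with $\sigma(g)$ close to $e$ is a product of a bounded number of root elements whose parameters are close to $0$ in $A$. Hence $\rho(g)\to e$ as $\sigma(g)\to e$. Locally compact groups are complete, so $\rho$ extends to a continuous homomorphism $\phi:\G(A)\to L$, and $\phi\circ x_\alpha=X_\alpha$.

The kernel of $\phi$ contains no non-trivial root element. By the normal structure theorem \cite{Vaserstein}, a normal subgroup of $\G(A)$ with this property is central. (The theorem applies because $r\geq2$ and the structure constants are invertible in $A$.) The centre of $\G(A)$ is finite, since the centre of $\G$ is \'etale.

It remains to prove that $\phi$ is proper, for then its image is closed and dense. Suppose that $g_j\to\infty$ in $\G(A)$ while $\phi(g_j)$ stays in a compact set. After passing to a subsequence, $g_j\to\infty$ in $\G(A_1)$ for some factor $A_1$ of $A$ which is a finite-dimensional algebra over a local field $F$. The adjoint representation of $\G(A_1)$ comes from a homomorphism of algebraic $F$-groups with finite kernel, so it is proper, and it takes values in matrices of determinant one. Root vectors generate $\g$, so we may assume that $\Ad(g_j)e_\alpha\to\infty$ in $\g\otimes A_1$ for some root $\alpha$.

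Fix an embedding $\G\subset\SL_n$ and consider, for $a\in F\subset A_1$,
$$P_j(a):=g_jx_\alpha(a)g_j^{-1}-1.$$
These are matrix polynomials of bounded degree with no constant term, and their linear coefficients tend to infinity. Fix $\pi\in F$ with $0<|\pi|<1$, and let $m_j$ be the least integer such that all the coefficients of $P_j(\pi^{m_j}a)$ have norm at most $1$. Then $m_j\to\infty$, and by minimality a subsequence of the polynomials $P_j(\pi^{m_j}a)$ converges to a non-zero polynomial $P$ with $P(0)=0$. For every $a\in F$ we get
$$g_jx_\alpha(\pi^{m_j}a)g_j^{-1}\longrightarrow1+P(a)\in\G(A).$$
The image under $\phi$ of the left-hand side tends to $e$, because $x_\alpha(\pi^{m_j}a)\to e$ and the $\phi(g_j)$ lie in a compact set. So the kernel of $\phi$ contains the infinitely many elements $1+P(a)$, a contradiction.
\end{proof}

We now determine $A$ for two kinds of targets. The first is in substance a special case of the results of \cite{Rapinchuk}.

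\begin{proposition}\label{real}
In Lemma \ref{ring}, suppose that $L$ is a closed subgroup of $\GL_d(\R)$. Then $A$ is a finite-dimensional real algebra.
\end{proposition}

\begin{proof}
The group $(A,+)$ is closed in its Zariski-closure, which is an abelian Lie group with finitely many components. So it is a compactly generated Lie group. Its identity component $A^0$ is an ideal, and the discrete ring $A/A^0$ is a quotient of $k$ whose additive group is finitely generated. Hence $A=A^0$.

Multiplication by the elements of $A$ gives a continuous family of endomorphisms of the maximal torus of $(A,+)$. Such a family is locally constant, so $1$ and $0$ act in the same way and the torus is trivial. Thus $(A,+)$ is a real vector space, and the product, being continuous and biadditive, is bilinear.
\end{proof}

In the second case we use a standard observation twice. Let $L$ be compactly generated, $V\subset L$ a compact open subgroup and $D\subset L$ a dense subgroup. Then
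\begin{equation}\label{cayley}
L=\langle F\rangle V\quad\text{for some finite }F\subset D.
\end{equation}
Indeed, take a symmetric compact generating set $Y=VYV$, and choose $F\subset D$ finite with $Y=FV$. Then $Y^j=F^jV$ for all $j\geq1$.

\begin{proposition}\label{tdlc}
In Lemma \ref{ring}, suppose that $L$ is compactly generated and totally disconnected and that $\rho$ has dense image. Then $(A,\sigma)$ is a completion of $k$.
\end{proposition}

\begin{proof}
We may assume that $\rho$ is non-trivial. Then $\sigma$ is injective, and $L$ is not compact because $\Gamma$ has no non-trivial finite quotient. Let $V\subset L$ be a compact open subgroup. The subgroup $\Delta:=\rho^{-1}(V)$ is commensurated. By \eqref{cayley} there is a finitely generated $\Gamma_0\subset\Gamma$ with $L=\rho(\Gamma_0)V$, and so $\Gamma=\Gamma_0\Delta$. If $k$ were algebraic over a finite field, $\Gamma_0$ would be finite and $L$ compact. If $\Delta$ were finite, $\Gamma$ would be finitely generated. So Proposition \ref{roots} applies, and $X_\theta(A)\cap V$ is infinite. Hence $A$ is not discrete.

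Let $J$ be a compact open subgroup of $(A,+)$. Then $O:=\{a\in A \mid aJ\subset J\}$ is an open subring. It is compact, because $J$ contains $\sigma(b)$ for some $b\in k^\times$ and $O\subset\sigma(b)^{-1}J$. As a commutative profinite ring, $O$ is the product of profinite local rings $O_\m$ indexed by its open maximal ideals. Let $e_\m$ be the corresponding idempotents and set $A_\m:=e_\m A$.

\begin{claim}\label{local}
Each $A_\m$ is a finite-dimensional algebra over a local field.
\end{claim}

The ring $\sigma^{-1}(O)$ is infinite and $O/\m$ is finite, so there is $\pi\in k^\times$ with $\sigma(\pi)\in\m$. If $k$ has characteristic zero we take for $\pi$ the characteristic $\ell$ of $O/\m$. The image of $\pi$ in $A_\m$ is a topologically nilpotent unit. Hence $A_\m=O_\m[1/\pi]$, and $\pi O_\m$ is open, so of finite index in $O_\m$. By the topological Nakayama lemma, $O_\m$ is a finitely generated module over $\Z_\ell$ in characteristic zero, and over $\F_p[[\pi]]$ in characteristic $p$. So $A_\m$ is finite-dimensional over $\Q_\ell$ or $\F_p((\pi))$. This proves Claim \ref{local}.

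\medbreak

It remains to see that there are finitely many $\m$. For a finite set $S$ of open maximal ideals put $e_S:=\sum_{\m\in S}e_\m$. Let $N_S$ be the closed subgroup of $L$ generated by the groups $X_\alpha(e_SA)$, and let $N'_S$ be the closed subgroup generated by the groups $X_\alpha((1-e_S)A)$.

These two subgroups commute. Indeed, let $a\in e_SA$ and $b\in(1-e_S)A$. If $\beta\neq-\alpha$, then $X_\alpha(a)$ and $X_\beta(b)$ commute by the commutator formula, as $ab=0$. For $\beta=-\alpha$, write $\alpha=\gamma+\gamma'$ with $\gamma,\gamma'\in\Phi$. The commutator formula for $[X_\gamma(a/N_{\gamma\gamma'}),X_{\gamma'}(e_S)]$ shows that $X_\alpha(a)$ lies in the group generated by the $X_\delta(e_SA)$ with $\delta\neq\alpha$. We are then back in the first case.

Together $N_S$ and $N'_S$ generate a subgroup containing $\rho(\Gamma)$, so $N_S$ is normal in $L$. Since $e_S\to1$ as $S$ increases, the union of the $N_S$ is a dense subgroup of $L$. By \eqref{cayley}, $L=N_SV$ for some $S$. Then $L/N_S$ is profinite and $\Gamma$ has dense image in it, so $L=N_S$. Therefore $N'_S$ is central in $L$. Conjugating by $\rho(h_\theta(t))$ with $t^2\neq1$, we get $\sigma(t^2-1)b=0$ for all $b\in(1-e_S)A$. Thus $A=e_SA=\prod_{\m\in S}A_\m$.
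\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}.]
We use the solution of Hilbert's fifth problem \cite{MZ}. The identity component $L^0$ has a largest compact normal subgroup $C_0$, and $L^0/C_0$ is a Lie group. Let $\mathfrak l$ be its Lie algebra and $\Ad_L:L\to\GL(\mathfrak l)$ the continuous representation given by conjugation. Apply Proposition \ref{real} to the closure of $\Ad_L(\rho(\Gamma))$, apply Proposition \ref{tdlc} to $L/L^0$, and then apply Lemma \ref{extension} to both. We obtain completions $(A_1,\sigma_1)$ and $(A_2,\sigma_2)$, with $A_1$ a real algebra and $A_2$ totally disconnected, and proper continuous homomorphisms with finite central kernels
$$\phi_1:\G(A_1)\to\GL(\mathfrak l),\qquad\phi_2:\G(A_2)\to L/L^0$$
that extend the homomorphisms induced by $\rho$.

Set $A:=A_1\times A_2$ and $\sigma:=(\sigma_1,\sigma_2)$. Then $\sigma$ has dense image. This is clear if $A_1=0$. Otherwise $k$ contains $\Q$, and by weak approximation the closure of $\sigma(\Q)$ contains the idempotent $(1,0)$, so the closure of $\sigma(k)$ contains both factors.

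\begin{claim}\label{bounded}
There is a neighbourhood $W$ of $e$ in $\G(A)$ such that $\rho(\sigma^{-1}(W))$ is relatively compact.
\end{claim}

The group $L$ has an open subgroup $L_1$ with a compact normal subgroup $C\supset C_0$ such that $L_1/C$ is a connected Lie group. The quotient $L_1/L^0C$ is both connected and totally disconnected, so $L^0/C_0$ maps onto $L_1/C$. Since $\phi_2$ is continuous, there is a relatively compact neighbourhood $N$ of $e$ in $\G(A)$ such that $X:=\sigma^{-1}(N)$ satisfies $\rho(X)\subset L_1$. Since $\phi_1$ is continuous, $\Ad_L(\rho(X))$ is relatively compact.

Choose a regular $t\in X\cap T(k)$. The image of $\rho(t)$ in $L_1/C$ is a product of finitely many exponentials of vectors that come from $\mathfrak l$. Its conjugates under $\rho(X)$ therefore form a relatively compact subset of $L_1/C$. As $C$ is compact, $\{\rho(xtx^{-1}) \mid x\in X\}$ is relatively compact in $L$. Claim \ref{bounded} now follows from Lemma \ref{conjugates}.

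\medbreak

Let $V$ be any symmetric neighbourhood of the identity in $L$. By Claim \ref{bounded} and the density of $\rho(\Gamma)$, finitely many left translates of $\rho^{-1}(V)$ cover $\sigma^{-1}(W)$. By Lemma \ref{sixteen}, $\rho(\sigma^{-1}(W'))\subset V^{16}$ for some neighbourhood $W'$ of $e$. Since $V$ is arbitrary, $\rho=\phi\circ\sigma$ for a continuous homomorphism $\phi:\G(A)\to L$. The composition of $\phi$ with the map $L\to\GL(\mathfrak l)\times L/L^0$ is $\phi_1\times\phi_2$. So $\phi$ is proper with finite central kernel. Its image is closed and dense, hence equal to $L$.
\end{proof}

\section{Meyer's theorem for Chevalley groups}

We will use Hrushovski's quasi-model theorem \cite[Theorem 4.2]{Hrushovski}, in the form recorded in \cite[Section 2.3]{MachadoLinear}.

\begin{theorem}[Hrushovski]\label{quasimodel}
Let $\L$ be an approximate subgroup generating a group $\Gamma$. There are a subgroup $\Gamma_0\subset\Gamma$ of finite index, a locally compact group $H$, a closed normal subgroup $E\simeq\R^n$ of $H$ on which conjugation preserves a Euclidean norm, and a map $f:\Gamma_0\to H$ such that:
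\begin{enumerate}
\item the set $\{f(gh)f(h)^{-1}f(g)^{-1}\mid g,h\in\Gamma_0\}$ is a bounded subset of $E$;
\item a subset $X\subset\Gamma_0$ is covered by finitely many left translates of $\L$ if and only if $f(X)$ is relatively compact.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}.]
Apply Theorem \ref{quasimodel} with $\Gamma=\G(k)$, so that $\Gamma_0=\Gamma$. By (1), $f$ induces a homomorphism $\rho:\Gamma\to L:=H/E$. Replacing $H$ by a closed subgroup, we may assume that $\rho$ has dense image. The group $L$ is generated by the relatively compact set $\rho(\L)$ together with any neighbourhood of the identity, so it is compactly generated. Let $(A,\sigma)$ and $\phi$ be given by Theorem \ref{rigidity}. Since $\phi$ is proper, $\sigma(\L)$ is relatively compact.

The action of $L$ on $E$ gives a homomorphism from $\Gamma$ to an orthogonal group. This homomorphism is trivial, by Theorem \ref{rigidity} applied to the closure of its image, because $\G(A')$ is not compact for any non-zero completion $A'$. So $E$ is central in $H$.

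Let $N$ be a relatively compact neighbourhood of $e$ in $\G(A)$, set $X:=\sigma^{-1}(N)$, and fix a regular $t\in T(k)$. As $\rho(X)$ is relatively compact, $f(X)\subset YE$ for some compact $Y\subset H$. As $E$ is central, the set $\{f(x)f(t)f(x)^{-1} \mid x\in X\}$ is relatively compact. By (1), $f$ is then bounded on $\{xt^{\pm1}x^{-1} \mid x\in X\}$, and also on the products of four elements of this set. By Lemma \ref{conjugates} and (2), finitely many left translates of $\L$ cover the preimage under $\sigma$ of some neighbourhood of $e$. Lemma \ref{sixteen} now gives a neighbourhood $W$ of $e$, which we take symmetric and relatively compact, with
\begin{equation}\label{window}
\sigma^{-1}(W)\subset\L^{16}.
\end{equation}
Set $\Omega:=\sigma(\L)W\cup W\sigma(\L)$. Then
$$\L\subset\sigma^{-1}(\Omega)=\L\sigma^{-1}(W)\cup\sigma^{-1}(W)\L\subset\L^{17}.$$

We turn to the bijection. The inclusions above show that a subset of $\Gamma$ is covered by finitely many left translates of $\L$ if and only if its image under $\sigma$ is relatively compact. So $(A,\sigma)$ determines the commensurability class of $\L$. Conversely, by looking at subsets of $x_\theta(k)$, we see that this class determines which subsets of $k$ have relatively compact image in $A$.

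Suppose that two completions $(A,\sigma)$ and $(A',\sigma')$ have the same such subsets. Let $V\subset A$ and $V'\subset A'$ be compact neighbourhoods of $0$. The set $B':=\sigma'^{-1}(V')$ has relatively compact image in $A$, so $bB'\subset\sigma^{-1}(V)$ for any $b\in k^\times$ with $\sigma(b)$ small enough. As $\sigma'(b)$ is a unit, $bB'$ is a neighbourhood of $0$ for the topology that $\sigma'$ induces on $k$. By symmetry, $\sigma$ and $\sigma'$ induce the same topology on $k$. Both $A$ and $A'$ are the Hausdorff completion of $k$ for this topology, so the two completions are isomorphic.

Finally, let $(A,\sigma)$ be any completion. Choose a compact neighbourhood $V$ of $0$ in $A$ and a topologically nilpotent unit $\pi\in A$. The sets $x_\alpha(V)$ and the elements $h_\alpha(\pi)$ generate $\G(A)$. So $\G(A)$ is generated by a symmetric relatively compact open set $\Omega$ containing $e$. Then $\L:=\sigma^{-1}(\Omega)$ is an approximate subgroup. The subgroup it generates has dense image in $\G(A)$ and contains $\sigma^{-1}(\Omega)$, so it is all of $\Gamma$.
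\end{proof}

\section{Consequences of Theorem \ref{main}}

A non-zero completion of $k$ has a local field as a quotient, and $k$ embeds in that field. So \eqref{window} gives the following.

\begin{corollary}\label{nolocal}
Suppose that $k$ embeds in no local field; for instance, $k$ is an infinite perfect field of positive characteristic. Then every approximate subgroup $\L$ generating $\G(k)$ satisfies $\L^{16}=\G(k)$.
\end{corollary}

The approximation constant of $\L$ controls the non-archimedean places that can appear in its completion.

\begin{proposition}\label{residue}
There is a constant $c$ depending only on $\G$ with the following property. Let $\L$ be a $K$-approximate subgroup generating $\G(k)$, with completion $(A,\sigma)$. If a non-archimedean local field $F$ is a quotient of $A$, then its residue field has at most $K^c$ elements.
\end{proposition}

\begin{proof}
Let $O$ be the ring of integers of $F$, let $q$ be the size of the residue field, and set $d:=\dim\G$. Let $X\subset\G(F)$ be the closure of the image of $\L$. It is a compact $K$-approximate subgroup. By \eqref{window}, $X^{16}$ contains an open subgroup of $\G(O)$. So $X$ generates $\G(F)$, and $\G(O)\subset X^{n}$ for some $n$.

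We use Shirshov's theorem (see \cite{Rowen}) in the following form. There is $j=j(d)$ such that, if all products of at most $j$ elements of a finite set of $d\times d$ matrices over $F$ are integral over $O$, then the $O$-algebra generated by this set is a finitely generated $O$-module. Some element of $\Ad(\G(F))$ is not integral over $O$, and it is a product of finitely many elements of $\Ad(X)$. So there is $g\in X^j$ such that $\Ad(g)$ has an eigenvalue of normalised absolute value greater than $1$, hence at least $q^{1/d}$.

Let $\mu$ be the Haar measure with $\mu(\G(O))=1$. By the Cartan decomposition, $g^m\in\G(O)t\G(O)$ for some $t\in T(F)$ with $|\theta(t)|=\|\Ad(g^m)\|\geq q^{m/d}$. The index of $\G(O)\cap t^{-1}\G(O)t$ in $\G(O)$ is at least $|\theta(t)|$, as one sees by intersecting with $x_\theta(O)$. Therefore
$$q^{m/d}\leq\mu\big(\G(O)g^m\G(O)\big)\leq\mu(X^{jm+2n})\leq K^{jm+2n}\mu(X)$$
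for all $m\geq1$. Letting $m\to\infty$ gives $q\leq K^{jd}$.
\end{proof}

Now let $k$ be a global field. For a finite set $S$ of places, possibly empty, set $k_S:=\prod_{v\in S}k_v$ and let $\mathbb A^S$ be the ring of adeles away from $S$. The group $\G(k)$ is a lattice in $\G(\mathbb A^S)\times\G(k_S)$ with dense projection to the second factor. This is a cut-and-project scheme, and the sets $\G(k)\cap(\G(\mathbb A^S)\times\Omega)$, with $\Omega$ a symmetric relatively compact neighbourhood of $e$, project to approximate lattices in $\G(\mathbb A^S)$ (see \cite{BH,Hrushovski}).

\begin{corollary}\label{global}
Let $k$ be a global field. The approximate subgroups generating $\G(k)$ are, up to commensurability, the sets $\{g\in\G(k)\mid(g_v)_{v\in S}\in\Omega\}$, with exactly one class for each finite set $S$ of places. Each is an approximate lattice in $\G(\mathbb A^S)$. For every $K$, the $K$-approximate subgroups generating $\G(k)$ fall into finitely many commensurability classes.
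\end{corollary}

\begin{proof}
By weak approximation the rings $k_S$ are completions of $k$, and they are pairwise non-isomorphic as such. Let $(A,\sigma)$ be any completion and let $A_1$ be one of its local factors. In characteristic zero set $k_0:=\Q$. In characteristic $p$ set $k_0:=\F_p(\pi)$, where $\pi\in k^\times$ is topologically nilpotent in $A_1$. In both cases the closure $F_0$ of $k_0$ in $A_1$ is the completion of $k_0$ at a place $v_0$. Since $k$ is finite over $k_0$, the $F_0$-span of the image of $k$ is finite-dimensional, hence closed, hence equal to $A_1$. So $A_1$ is a quotient of $k\otimes_{k_0}F_0=\prod_{v\mid v_0}k_v$, and being local it is one of the $k_v$. Distinct factors give distinct places because $\sigma(k)$ is dense. Thus $A=k_S$ for some $S$, and Theorem \ref{main} gives the first two assertions.

The last assertion follows from Proposition \ref{residue}, as only finitely many places of $k$ are archimedean or have a residue field with at most $K^c$ elements.
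\end{proof}

\end{document}
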